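# The cop number of a graph is sublinear in its genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every connected graph of Euler genus $g$ has cop number at most $g\,2^{-(1-o(1))\sqrt{\log g}}$. All previous upper bounds were linear in $g$. In particular, Schröder's conjecture, that $\gamma+3$ cops suffice on graphs of orientable genus $\gamma$, holds for all sufficiently large $\gamma$.

## 1. Introduction

Graphs are finite and simple, and $\log$ is the binary logarithm. In the game of Cops and Robbers on a connected graph $G$, the cops choose their starting vertices and then the robber chooses his. The two sides move alternately, cops first. In a move, each player on the moving side stays still or crosses one edge. The *cop number* $c(G)$ is the least number of cops that can force a cop and the robber to occupy the same vertex.

### Previous results

Aigner and Fromme [1] proved that $c(G)\le 3$ for planar $G$. For graphs of orientable genus $\gamma$, the successive upper bounds are:

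- $2\gamma+3$, by Quilliot [15];
- $\lfloor 3\gamma/2\rfloor+3$, by Schröder [16];
- $(4\gamma+10)/3$, by Bowler, Erde, Lehner and Pitz [5];
- $(3-\sqrt3+o(1))\gamma\approx1.268\gamma$, announced by Erde and Lehner [9].

Clarke, Fiorini, Joret and Theis [6] showed that the maximum cop number for non-orientable genus $g$ is at most that for orientable genus $g-1$. So the cop number is at most linear in the Euler genus.

Schröder [16] conjectured in 2001 that $c(G)\le\gamma+3$. This was known only for $\gamma\le3$ (see [5, 10]). Mohar [13] gave examples with cop number at least $\gamma^{1/2-o(1)}$ and conjectured that the exponent $1/2$ is correct (see also [3]). Whether any sublinear bound holds has remained open. The question was recently raised again by Bose, Esperet, Hodor, Joret, Micek and Rambaud [4], who proved a sublinear bound in terms of the vertex cover number.

In terms of the number $n$ of vertices, Scott and Sudakov [17] and Lu and Peng [11] proved $c(G)\le n2^{-(1-o(1))\sqrt{\log n}}$. Erde [8] and, independently, Geneson (see [8]) recently improved this to $n^{3/4+o(1)}$. These results give no bound in terms of genus, because graphs of a given genus can be arbitrarily large.

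### New results

Write $\operatorname{eg}(G)$ for the Euler genus of $G$: the least value of $2-\chi(\Sigma)$ over closed surfaces $\Sigma$, orientable or not, in which $G$ embeds.

**Theorem 1.** *There is an absolute constant $A$ such that, for every $g\ge2$, every connected graph $G$ with $\operatorname{eg}(G)\le g$ satisfies*
$$c(G)\le A\,\frac{g\,(\log g)^{5/2}}{2^{\sqrt{\log g}}}.$$

A graph of orientable genus $\gamma$ has Euler genus at most $2\gamma$, which gives the following.

**Corollary 2.** *Connected graphs of orientable genus $\gamma$ have cop number $o(\gamma)$. In particular, Schröder's conjecture holds for all sufficiently large $\gamma$.*

The threshold in Corollary 2 is effective but very large. We do not settle the remaining finitely many values of $\gamma$, nor Mohar's conjecture.

### Method

Scott and Sudakov [17] place cops at random and consider the robber's possible positions at geometrically increasing times. Each set of positions splits into an expanding part, which the cops occupy by Hall's theorem, and a non-expanding part, from which few new positions can be reached. Their argument needs small diameter, which they obtain by deleting long geodesics. That step is unavailable here, since deleting a long geodesic need not reduce the genus.

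We instead work at the least radius $R$ at which a ball carries more than half of the genus. We cut the graph into planar parts by $O(g)$ geodesics, and call a vertex *dense* or *sparse* according to how many of them pass nearby.

The dense vertices are covered by few small balls. This lets $o(g)$ cops prevent the robber from travelling distance $R$ through dense vertices (Section 4). If he visits a sparse vertex, we apply the Scott–Sudakov argument to segments of the geodesics. He is then trapped unless he runs away from the ball (Section 5). Together these strategies halve the genus of his territory at a cost of $o(g)$ cops (Section 6).

## 2. Preliminaries

We write $d$ for distance in $G$, and $B(X,r)$ for the set of vertices within distance $r$ of a vertex or set $X$. A *geodesic* is a shortest path in $G$, possibly a single vertex. We often identify a path with its vertex set.

We use three standard facts about Euler genus [12, 14]. It is monotone under taking subgraphs. Adding an edge increases it by at most $2$. It is additive over connected components, so for every $X\subseteq V(G)$,
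$$\operatorname{eg}(G[X])+\operatorname{eg}(G-X)\le\operatorname{eg}(G).\tag{1}$$

### Guarding a geodesic

When describing a part of the game, we denote the robber's successive positions by $x_0,x_1,\dots$. The cops' *reply at time $t$* is the move they make while he is at $x_t$. A set is *guarded from time $t_0$* if, whenever $t\ge t_0$ and $x_t$ is in the set, the robber is captured no later than the reply at time $t$.

We need a timed version of the guarding lemma of Aigner and Fromme [1]. A *target* on a path $P$ is a sequence $y_0,y_1,\dots$ of its vertices, with consecutive terms equal or adjacent on $P$, such that the cops know $y_t$ at time $t$. A cop on $P$ *pursues* the target if, in the reply at time $t$, she steps along $P$ towards $y_t$, or stays still if she is already there.

**Lemma 3.** *Suppose a cop starts at $p\in P$ and pursues a target. If $d_P(p,y_t)\le t+1$, then for every $t'\ge t$ she is at $y_{t'}$ after the reply at time $t'$.*

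*Proof.* Once she ends a move on the target, she does so in every later move. Until then the target cannot pass her, so she always moves in the same direction. If she has not reached it after $t+1$ moves, then $d_P(p,y_t)>t+1$. ∎

For a geodesic $P=p_0\dots p_m$, the robber's *shadow* is the target $y_t=p_{\min\{d(p_0,x_t),m\}}$. It equals $x_t$ whenever $x_t\in P$. Lemma 3 therefore gives:

- **(G1)** A cop who at time $0$ is within distance $a$ of a geodesic of length at most $e$ can guard it from time $\max\{0,a+e-1\}$. She walks to it and then pursues the shadow.
- **(G2)** A cop who starts at $p_0$ and pursues the shadow guards $P$ from any time $t$ at which $d(p_0,x_t)\le t$.

### Cutting the surface

A *root path* in a rooted tree is the path from a vertex to the root. The next lemma follows from the tree–cotree decomposition (see Eppstein [7]).

**Lemma 4.** *Let $H$ be a connected graph with $\operatorname{eg}(H)\le g$, let $T$ be a rooted spanning tree, and let $\emptyset\ne S\subseteq V(H)$. There is a family of at most $4g+2|S|$ sets, called bags, each a union of at most six root paths, whose union $U$ satisfies:*

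1. *$S\subseteq U$;*
2. *for each component $C$ of $H-U$, some bag contains its neighbourhood $N_H(C)$;*
3. *$H-U$ is planar.*

*Proof.* Embed $H$ in a surface $\Sigma$ of Euler genus $\operatorname{eg}(H)$. Add vertices and edges inside the faces to obtain a simplicial triangulation, and extend $T$ to a spanning tree with the same root. Every root path of the new tree meets $V(H)$ in a root path of $T$. The conclusions are inherited by $H$ on intersecting each bag with $V(H)$, so we may assume that $H$ is a triangulation.

Let $J$ be the graph whose nodes are the triangles, two being adjacent if they share an edge not in $T$. For a triangle $x$, let $\beta(x)$ be the union of the root paths of its three corners. For $u\in V(H)$, put $J_u=\{x:u\in\beta(x)\}$.

We claim that $J_u$ is connected in $J$. It consists of the triangles with a corner in the subtree formed by $u$ and its descendants. The boundary of a thin disc around this subtree is a closed curve visiting exactly these triangles. The only edge of $T$ that it crosses is the edge from $u$ to its parent, if there is one, and it crosses that edge once. Omitting this crossing leaves a walk in $J$ with node set $J_u$, proving the claim.

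Taking $u$ to be the root shows that $J$ is connected. Also, $J_u\cap J_w\ne\emptyset$ for every edge $uw$ of $H$.

Let $J_0$ be a spanning tree of $J$. By Euler's formula, $J$ has $2-\chi(\Sigma)\le g$ edges outside $J_0$. Let $X_0$ consist of their ends, together with one triangle incident with each vertex of $S$. Root $J_0$ at a node of $X_0$, and let $X$ be the closure of $X_0$ under least common ancestors. Then $|X|\le2|X_0|\le4g+2|S|$.

For $x\in X$, let $x^+$ be its nearest proper ancestor in $X$, with $x^+=x$ for the root. Since $X$ is closed under least common ancestors and contains the ends of all edges outside $J_0$, each component of $J-X$ has its neighbourhood in some pair $\{x,x^+\}$. Take as bags the sets $\beta(x)\cup\beta(x^+)$ for $x\in X$. Property 1 is immediate.

Let $C$ be a component of $H-U$. The set $\bigcup_{u\in C}J_u$ is connected and avoids $X$, so it lies in a component $L$ of $J-X$. If $w\in N_H(C)$, then $J_w$ meets both $L$ and $X$, so it contains a neighbour of $L$. This proves property 2.

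Finally, let $F$ be the set of edges of $H$ dual to $E(J)\setminus E(J_0)$. The space $\Sigma\setminus(T\cup F)$ is obtained by gluing the open triangles along the tree $J_0$, so it is an open disc. Deleting a pendant vertex from an embedded graph whose complement is an open disc preserves that property. The set $U$ is closed under taking ancestors in $T$ and contains the ends of all edges in $F$. Repeatedly deleting leaves outside $U$ therefore shows that $\Sigma\setminus(T[U]\cup F)$ is an open disc. This disc contains $H-U$. ∎

## 3. Set-up

Theorem 1 will follow from the next statement. Let $c^*(g)$ be the maximum cop number of a connected graph of Euler genus at most $g$. It is finite by [6, 15].

**Proposition 5.** *Let $g$ be sufficiently large and let $k=\lfloor\sqrt{\log g}\rfloor-2$. Every connected graph $G$ with $\operatorname{eg}(G)=g$ satisfies*
$$c(G)\le c^*(\lfloor g/2\rfloor)+O(gk^52^{-k}).$$

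Fix such a graph $G$. All implicit constants are absolute. Note that
$$2^{k^2+3k}\le g\qquad\text{and}\qquad\log g=O(k^2).\tag{2}$$

Choose a vertex $v$ and an integer $R$, with $R$ as small as possible, such that $\operatorname{eg}(G[B(v,R)])>g/2$. Then $R\ge1$. By minimality and (1),
$$\operatorname{eg}(G[B(y,R-1)])\le g/2\ \text{ for all }y,\qquad\operatorname{eg}(G-B(v,R))<g/2.\tag{3}$$

The *level* of a vertex $x$ is $\ell(x)=d(v,x)$. Apply Lemma 4 to a breadth-first search tree rooted at $v$, with $S=\{v\}$. We obtain $b\le4g+2$ bags, with union $U$. For each bag, fix at most six geodesics starting at $v$ whose union it is, and call them its *paths*. For each component $C$ of $G-U$, fix a bag $Y(C)\supseteq N_G(C)$.

For $0\le i\le k$, define
$$u_i=3R\left(\frac{k+2}{2k}\right)^{k-i},\qquad t_i=\lfloor u_i\rfloor,$$
and put $\tau=t_0$. Thus $t_0\le\dots\le t_k=3R$. Since $1\le(1+2/k)^k<8$,
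$$3R\,2^{-k}\le u_0<\tau+1\qquad\text{and}\qquad\tau\le24R\,2^{-k}.\tag{4}$$

A vertex $x\in B(v,3R)$ is *dense* if $B(x,\tau)$ meets at least $4^k$ bags, and *sparse* otherwise. Vertices outside $B(v,3R)$ are neither.

## 4. A barrier for the dense vertices

**Lemma 6.** *There is a set $Z$, a union of $O(gk^22^{-k})$ geodesics, such that every walk in $G-Z$ consisting of dense vertices has its ends at distance less than $R$ in $G$.*

*Proof.* We may assume that dense vertices exist.

**Step 1: few small balls cover the dense vertices.** Let $S$ be a maximal set of dense vertices with pairwise distances greater than $4\tau$. Every dense vertex lies in $B(S,4\tau)$.

Let $P$ be a path of a bag. For each $x\in S$ within distance $\tau$ of $P$, choose a vertex of $P\cap B(x,\tau)$. The chosen vertices have levels at most $3R+\tau$. They are at pairwise distance at least $2\tau+1$ on a geodesic from $v$, so their levels differ by at least $2\tau+1$. By (4), their number is at most
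$$1+\frac{3R+\tau}{2\tau+1}\le2^k+2\le2^{k+1}.$$
Double counting gives $4^k|S|\le6b\,2^{k+1}$. Hence
$$|S|\le12b\,2^{-k}\le g.$$
If $\tau=0$, then $S$ contains all dense vertices and we take $Z=S$. Assume from now on that $\tau\ge1$.

**Step 2: cut these balls by short geodesics.** Let $H=G[B(S,4\tau)]$. For each vertex of $H$ outside $S$, choose as its parent a neighbour closer to $S$. This defines a spanning forest of $H$ with root set $S$. Its root paths are geodesics of $G$ of length at most $4\tau$.

Add a new vertex $z$ adjacent to every vertex of $S$. The resulting graph has Euler genus at most $g+2|S|\le3g$, and the forest extends to a spanning tree rooted at $z$. Apply Lemma 4 with this tree and the set $S$, obtaining at most $14g$ bags. Delete $z$ from their paths and discard empty paths. We get a family $\mathcal Q$ of at most $84g$ root paths of the forest. Its union $U'$ contains $S$, and the neighbourhood in $H$ of each component of $H-U'$ is covered by at most six members of $\mathcal Q$.

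Let $C$ be such a component. The forest path from any $x\in C$ to its root must leave $C$, since $S\subseteq U'$. It therefore meets one of the six paths covering $N_H(C)$. Consequently $C$ is contained in at most six trees of the forest. Each tree has diameter at most $8\tau$ and $C$ is connected, so
$$d(x,y)\le6\cdot8\tau+5\le53\tau\qquad\text{for all }x,y\in C.\tag{5}$$

**Step 3: select a small fraction of the geodesics.** Form an auxiliary graph on $\mathcal Q$ by joining two paths if their distance in $G$ is at most $55\tau$. Put
$$h=2^{k-13},\qquad\varepsilon=\frac{\log(84g)}{h}.$$
For large $g$ we have $h\ge1$ and $\varepsilon\le1$.

We use the standard ball-growing procedure [2]. Choose a node of the remaining auxiliary graph, and let $N_r$ be the ball of radius $r$ around it in that graph. Take the least $r\ge0$ with $|N_{r+1}|\le(1+\varepsilon)|N_r|$. Then $84g\ge(1+\varepsilon)^r\ge2^{\varepsilon r}$, so $r\le h$. Call $N_r$ a *cluster*, *select* the paths in $N_{r+1}\setminus N_r$, remove $N_{r+1}$, and repeat until no nodes remain.

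At most $\varepsilon|\mathcal Q|=O(gk^22^{-k})$ paths are selected. Let $Z$ be their union. Every other path lies in a cluster, and no auxiliary edge joins different clusters.

Consider a walk of dense vertices avoiding $Z$. It lies in $H$. If it avoids $U'$, its ends are within distance $53\tau$ by (5). Otherwise, (5) shows that its successive visits to $U'$ are within distance $55\tau$ of each other. All these visits thus lie on paths of a single cluster.

Any two paths of a cluster are joined by at most $2h$ auxiliary edges. The ends of the walk are within distance $54\tau$ of its first and last visits to $U'$, respectively. So in all cases the distance between the ends is at most
$$2\cdot54\tau+(2h+1)\,4\tau+2h\cdot55\tau\le120(h+1)\tau\le\frac{120\cdot24}{2^{12}}R<R,$$
by (4). ∎

## 5. A trap for the sparse vertices

**Lemma 7.** *There is a team of $O(gk^52^{-k})$ cops, with a state called ready, that has the following properties.*

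1. *From any positions in $B(v,6R)$, the team can become ready within $12R$ moves and then stay ready, however the robber plays.*
2. *Suppose the team is ready when the robber arrives at a sparse vertex $x_0$. Then it has a strategy ensuring one of these outcomes:*
   - *(a) the robber is captured;*
   - *(b) from some time $t\le3R$ on, he is confined to one component of $G-U$;*
   - *(c) $\ell(x_t)>t$ for all $0\le t\le3R$, and the whole team is in $B(v,6R)$ after the reply at time $3R$.*

*Proof.* The strategy has $k$ stages, indexed by $0\le i<k$. Stage $i$ controls the robber between times $t_i$ and $t_{i+1}$.

**Step 1: segments.** Put $e_i=\lfloor u_{i+1}/k\rfloor$ and $\delta_i=e_i+1$. We have $k\delta_i>u_{i+1}\ge t_{i+1}$, and
$$2e_i+t_{i+1}\le(1+2/k)u_{i+1}=2u_i<2t_i+2.$$
By integrality,
$$t_{i+1}+1\le k\delta_i\qquad\text{and}\qquad2e_i+(t_{i+1}-t_i)-1\le t_i.\tag{6}$$

For a path $P$ of a bag and an integer $m$, let $P[m]$ be the vertex of $P\cap B(v,6R)$ whose level is closest to $m$.

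A *mark* of a bag $Y$ is a triple $(Y,P,j)$, where $P$ is a path of $Y$ and $j\in\{-k,\dots,k\}$. Each bag has at most $s=6(2k+1)$ marks. The set $\Omega$ of all marks has size $O(gk)$, which is at most $g^2$.

Given an integer $\lambda\in[0,3R]$, the *stage-$i$ segment* of the mark $a=(Y,P,j)$ is
$$\sigma_i^\lambda(a)=\bigl\{P[m]:m\in\mathbb Z,\ \lfloor m/\delta_i\rfloor=\lfloor\lambda/\delta_i\rfloor+j\bigr\}.$$
It is a geodesic of length at most $e_i$, and it contains $P[\lambda+j\delta_i]$. For $X\subseteq\Omega$, define
$$\Gamma_i^\lambda(X)=\bigl\{a'\in\Omega:\ d\bigl(\sigma_i^\lambda(a),\sigma_i^\lambda(a')\bigr)\le t_{i+1}-t_i\text{ for some }a\in X\bigr\}.$$

The map $\Gamma_i^\lambda$ depends only on $i$ and $\lfloor\lambda/\delta_i\rfloor$. By (4), $\delta_i>u_0/k\ge3R/(k2^k)$. Hence there are at most $k^22^k\le g$ such maps, however large $R$ is.

**Step 2: a random set of marks.** Put $K=(2^k-1)/s$. We claim that there is a set $\Omega^*\subseteq\Omega$ of size $O(gk^42^{-k})$ such that, for all $i$, $\lambda$ and $X\subseteq\Omega$,
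$$|\Gamma_i^\lambda(X)|\ge K|X|\quad\Longrightarrow\quad|\Gamma_i^\lambda(X)\cap\Omega^*|\ge|X|.\tag{7}$$

Include each mark independently with probability $p=40(\ln g)/K$. By (2), $p=O(k^32^{-k})$, so $p<1$. Suppose $|X|=r\ge1$ and the hypothesis of (7) holds. Then $|\Gamma_i^\lambda(X)\cap\Omega^*|$ is binomial with mean $\mu\ge40r\ln g$. By Chernoff's inequality, it is less than $r$ with probability at most $e^{-\mu/8}\le g^{-5r}$. Thus (7) fails somewhere with probability at most
$$g\sum_{r\ge1}g^{2r}g^{-5r}<\tfrac12.$$
By Markov's inequality, $|\Omega^*|\le2p|\Omega|$ with probability at least $1/2$. This proves the claim. Fix such a set $\Omega^*$.

**Step 3: the team.** There is one *patrol cop* $(i,a)$ for each stage $i$ and each $a\in\Omega^*$. There are also $\lceil6g2^{-k}\rceil$ *reserve cops*. The total is $O(gk^52^{-k})$.

If $a=(Y,P,j)$ and the robber is at $x$, the target of the cop $(i,a)$ is
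$$P\bigl[\min\{\ell(x),3R\}+j\delta_i\bigr].$$
This target moves by at most one edge of $P$ per round. The team is *ready* if its latest reply left every patrol cop on her target and every reserve cop at $v$.

From $B(v,6R)$, all cops can reach $v$ in $6R$ moves. By Lemma 3, the patrol cops then reach their targets within $6R$ further moves and can stay on them. This proves property 1.

**Step 4: the assignment.** Suppose the team is ready and the robber arrives at a sparse vertex $x_0$ from $x_{-1}$. Fix $\lambda=\min\{\ell(x_{-1}),3R\}$, and omit the superscript $\lambda$ from now on. Each patrol cop $(i,a)$ stands in $\sigma_i(a)$, and $|\ell(x_0)-\lambda|\le1$.

For $0\le t\le t_{i+1}$ we have $\ell(x_t)\le6R$, and $|\ell(x_t)-\lambda|\le k\delta_i$ by (6). Therefore:
$$\text{if }0\le t\le t_{i+1}\text{ and }x_t\text{ lies in a bag }Y,\text{ then }x_t\in\sigma_i(a)\text{ for some mark }a\text{ of }Y.\tag{8}$$

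At time $0$ the cops compute families of bags $W_0\subseteq\dots\subseteq W_k$ as follows. Let $W_0$ consist of the bags meeting $B(x_0,\tau)$, together with $Y(C)$ if $x_0$ lies in a component $C$ of $G-U$. Since $x_0$ is sparse, $|W_0|\le4^k$.

Given $W_i$, let $M_i$ be the set of marks of its bags. Choose an inclusion-maximal set $A_i\subseteq M_i$, possibly empty, with
$$|\Gamma_i(A_i)|\le K|A_i|,$$
and put $D_i=M_i\setminus A_i$. Obtain $W_{i+1}$ from $W_i$ by adding every bag that has a mark in $\Gamma_i(A_i)$. Then $|W_{i+1}|\le(1+Ks)|W_i|=2^k|W_i|$. By (2),
$$|W_k|\le2^{k^2+2k}\le g2^{-k}.\tag{9}$$

Every nonempty $X\subseteq D_i$ has $|\Gamma_i(X)|>K|X|$, since otherwise it could be added to $A_i$. By (7) and Hall's theorem, there is an injection $f_i:D_i\to\Omega^*$ with $f_i(a)\in\Gamma_i(\{a\})$ for all $a\in D_i$.

Starting at time $0$, the cops act simultaneously as follows.

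- For each $i$ and $a\in D_i$, the cop $(i,f_i(a))$ goes to guard $\sigma_i(a)$. She starts within distance $e_i+t_{i+1}-t_i$ of this segment, whose length is at most $e_i$. By (G1) and (6), she guards it from time $t_i$.
- For each path of each bag in $W_k$, a reserve cop pursues the robber's shadow on that path, starting from $v$. There are enough reserve cops by (9).
- All other cops stand still.

They continue through the reply at time $3R$. If $\ell(x_t)\le t$ for some $t\le3R$, they continue forever.

**Step 5: the robber meets only bags of $W_k$.** Assume that the robber is never captured. We prove the following by induction on $i=0,\dots,k$.

> $(\mathrm I_i)$ For $0\le t\le t_i$, every bag containing $x_t$ belongs to $W_i$.

First note that $(\mathrm I_i)$ implies:

> $(\mathrm{II}_i)$ If $0\le t\le t_i$ and $x_t$ lies in a component $C$ of $G-U$, then $Y(C)\in W_i$.

Indeed, either $x_0\in C$, in which case $Y(C)\in W_0$, or the robber entered $C$ from a vertex of $N_G(C)\subseteq Y(C)$ at an earlier time.

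Statement $(\mathrm I_0)$ holds by the definition of $W_0$. Assume $(\mathrm I_i)$, and suppose $x_t$ lies in a bag $Y$, where $t_i<t\le t_{i+1}$. Let $t'$ be the first time in $[t_i,t]$ with $x_{t'}\in U$.

The vertex $x_{t'}$ lies in a bag of $W_i$. If $t'=t_i$, this follows from $(\mathrm I_i)$. Otherwise $x_{t_i},\dots,x_{t'-1}$ lie in one component $C$ of $G-U$, so $x_{t'}\in Y(C)$, and $(\mathrm{II}_i)$ applies.

By (8), $x_{t'}\in\sigma_i(a)$ for some $a\in M_i$. The segments of marks in $D_i$ are guarded from time $t_i$, so $a\in A_i$. Again by (8), $x_t\in\sigma_i(a')$ for some mark $a'$ of $Y$. Since $d(x_{t'},x_t)\le t_{i+1}-t_i$, we have $a'\in\Gamma_i(A_i)$. Hence $Y\in W_{i+1}$, which proves $(\mathrm I_{i+1})$.

**Step 6: the outcome.** Suppose $\ell(x_t)\le t$ for some $t\le3R=t_k$. By (G2), the reserve cops guard every bag of $W_k$ from time $t$. Since the robber is not captured, $(\mathrm I_k)$ gives $x_t\notin U$. Let $C$ be the component of $G-U$ containing $x_t$. By $(\mathrm{II}_k)$, its neighbourhood is guarded, so he never leaves $C$. This is outcome (b).

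Otherwise $\ell(x_t)>t$ for all $0\le t\le3R$. After the reply at time $3R$, each patrol cop is on a segment, and hence in $B(v,6R)$. Each reserve cop has made at most $3R+1\le6R$ steps from $v$. This is outcome (c). ∎

## 6. Halving the genus

*Proof of Proposition 5.* Use one cop for each geodesic in Lemma 6, and five teams from Lemma 7. This is $O(gk^52^{-k})$ cops in all. They start at $v$. After finitely many moves, $Z$ is permanently guarded and all five teams are ready. We consider the game from then on.

Whenever the robber is at a sparse vertex and no alarm is in progress, the cops raise an *alarm*, and one team follows the strategy of Lemma 7(2). In outcome (c), the alarm ends after the reply at time $3R$, measured from its start, and the team gets ready again. In the other outcomes the alarm never ends.

The teams answer alarms in cyclic order. Successive alarms start at least $3R+1$ rounds apart. A team is ready again at most $15R+1$ rounds after the start of its alarm. Thus five teams suffice.

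**Claim.** *If the robber is never captured, then from some time on he stays in one connected induced subgraph of Euler genus at most $g/2$.*

Such a robber never visits $Z$. If some alarm has outcome (b), the claim holds because $G-U$ is planar. There are two other cases.

*Case 1: no alarm is ever raised.* If the robber never visits $B(v,R)$, he stays in a component of $G-B(v,R)$, and (3) applies.

Suppose he visits $y\in B(v,R)$. If he later reached distance $R$ from $y$, his walk from $y$ to the first such vertex would lie in $B(v,2R)$. As no alarm is raised, this walk would consist of dense vertices, contradicting Lemma 6. So he stays in $B(y,R-1)$, and again (3) applies.

*Case 2: there is an alarm, and every alarm has outcome (c).* We show that the robber never enters $B(v,R)$ after the first alarm ends.

At the end of any alarm, his level exceeds $3R$. It then stays above $2R$ for as long as no new alarm is raised. Otherwise, consider his first arrival at level $2R$ and his last visit to level $3R$ before it. The walk between them consists of dense vertices and has its ends at distance at least $R$, contradicting Lemma 6.

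Hence the next alarm, if there is one, starts at a vertex $x_0$ of level at least $2R$. Throughout that alarm,
$$\ell(x_t)\ge2R-t\qquad\text{and}\qquad\ell(x_t)>t.$$
Adding these inequalities gives $\ell(x_t)>R$. So after the first alarm the robber stays in a component of $G-B(v,R)$. By (3), the claim follows.

Finally, add $c^*(\lfloor g/2\rfloor)$ further cops. They cycle repeatedly through the finitely many connected induced subgraphs $H$ of $G$ with $\operatorname{eg}(H)\le g/2$. For each $H$, they walk to the starting position of a winning strategy on $H$. They then follow that strategy until the robber is captured or is outside $H$.

Each attempt takes finite time. If the robber were never captured, then by the claim some attempt would begin on a subgraph that he never leaves again. That attempt would capture him, a contradiction. ∎

*Proof of Theorem 1.* Let $\varphi(x)=x(\log x)^{5/2}2^{-\sqrt{\log x}}$. This function is increasing for $x\ge2$, and $\varphi(x/2)/\varphi(x)\to1/2$. Also $gk^52^{-k}=O(\varphi(g))$.

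By Proposition 5, there are constants $g_0\ge4$ and $A_0$ such that, for all $g>g_0$, we have $\varphi(g/2)\le\frac23\varphi(g)$, and every connected graph $G$ of Euler genus $g$ satisfies
$$c(G)\le c^*(\lfloor g/2\rfloor)+A_0\varphi(g).$$

Choose $A\ge3A_0$ so that $c^*(g)\le A\varphi(g)$ for $2\le g\le g_0$. We prove the same inequality for $g>g_0$ by induction. Graphs of Euler genus less than $g$ are covered by the induction hypothesis and the monotonicity of $\varphi$. If $\operatorname{eg}(G)=g$, then
$$c(G)\le A\varphi(g/2)+A_0\varphi(g)\le A\varphi(g).\qquad∎$$

## References

[1] M. Aigner and M. Fromme, A game of cops and robbers, *Discrete Appl. Math.* 8 (1984).

[2] B. Awerbuch, Complexity of network synchronization, *J. ACM* 32 (1985).

[3] A. Bonato and B. Mohar, Topological directions in Cops and Robbers, *J. Comb.* 11 (2020).

[4] P. Bose, L. Esperet, J. Hodor, G. Joret, P. Micek and C. Rambaud, Cops and robber in graphs with bounded vertex cover number, arXiv:2602.07435 (2026).

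[5] N. Bowler, J. Erde, F. Lehner and M. Pitz, Bounding the cop number of a graph by its genus, *SIAM J. Discrete Math.* 35 (2021).

[6] N. E. Clarke, S. Fiorini, G. Joret and D. O. Theis, A note on the Cops & Robber game on graphs embedded in non-orientable surfaces, arXiv:0803.0538.

[7] D. Eppstein, Dynamic generators of topologically embedded graphs, *Proc. SODA* (2003).

[8] J. Erde, A proof of the weak Meyniel Conjecture, arXiv:2611.36721 (2026).

[9] J. Erde and F. Lehner, Improved bounds on the cop number of a graph drawn on a surface, *Extended Abstracts EuroComb 2021*.

[10] F. Lehner, On the cop number of toroidal graphs, arXiv:1904.07946.

[11] L. Lu and X. Peng, On Meyniel's conjecture of the cop number, *J. Graph Theory* 71 (2012).

[12] G. L. Miller, An additivity theorem for the genus of a graph, *J. Combin. Theory Ser. B* 43 (1987).

[13] B. Mohar, Notes on Cops and Robber game on graphs, arXiv:1710.11281.

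[14] B. Mohar and C. Thomassen, *Graphs on Surfaces*, Johns Hopkins University Press, 2001.

[15] A. Quilliot, A short note about pursuit games played on a graph with a given genus, *J. Combin. Theory Ser. B* 38 (1985).

[16] B. S. W. Schröder, The copnumber of a graph is bounded by $\lfloor\frac32\operatorname{genus}(G)\rfloor+3$, in *Categorical Perspectives*, Birkhäuser, 2001.

[17] A. Scott and B. Sudakov, A bound for the cops and robbers problem, *SIAM J. Discrete Math.* 25 (2011).
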